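\documentclass[aps,preprint]{revtex4}
\usepackage{amsmath,amssymb}
\newcommand{\eps}{\varepsilon}
\newcommand{\sech}{\operatorname{sech}}
\newcommand{\sgn}{\operatorname{sign}}

\begin{document}
\title{Chaotic exchanges of energy between interacting resonances in the exact equations of deep water waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the exact equations of two-dimensional periodic gravity waves in infinite depth have solutions which exchange energy chaotically. Up to small errors, these solutions are carried by six modes forming two mirror-image five-wave resonances. For waves of amplitude $\eps$, the actions of the modes perform bursts of size $\eps^{5/2}$. The directions of $c\,\eps^{-1/2}$ successive bursts, which fill a time of order $\eps^{-3}$, can be prescribed arbitrarily by adjusting one initial phase. As a consequence, the flow amplifies some perturbations by a factor $\exp(c'\eps^{-1/2})$. We also prove that the model of two coupled Benjamin-Feir resonances of Benzekri, Chandre, Lima and Vittot, in which chaos was observed numerically, has a Smale horseshoe.
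\end{abstract}

\maketitle

\section{Introduction}

In 1968, Zakharov~\cite{Za} gave the Hamiltonian formulation of surface waves, in which the Benjamin-Feir instability appears as an interaction of four waves. Chaotic behavior was later observed numerically in truncations of this Hamiltonian by Caponi {\it et al.}~\cite{CSY} and by Zufiria~\cite{Zu}. Benzekri {\it et al.}~\cite{BCLV} built a reversible truncation with six modes, made of a Benjamin-Feir resonance and its mirror image. They reduced it to two degrees of freedom, and their Poincar\'e sections show chaotic exchanges of energy.

As these authors point out, their resonant term is present because the truncation precedes the normal form. In the exact equations its coefficient vanishes~\cite{DZ,CW}, and the normal form of order four is integrable. Berti, Feola and Pusateri~\cite{BFP} justified this normal form and proved that waves of amplitude $\eps$ exist for a time of order $\eps^{-3}$. He, Xiao and Cao~\cite{HXC} reach longer times under nonresonance conditions on the data. Integrability fails formally at order five~\cite{CW,DLZ}, where the interaction coefficients are known~\cite{DLZ,Lv,ACUZZ}. Lucas {\it et al.}~\cite{Lu} singled out the six-mode arrangement of five-wave resonances used below. They reported that its truncated normal form is not integrable, and studied the resonance numerically and experimentally. A transfer of energy has been proved for waves with nonzero constant vorticity~\cite{LMMT}. We know of no proof of chaotic exchanges for water waves.

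Such proofs exist for other equations. Giuliani {\it et al.}~\cite{GGMP} treat semilinear wave, beam and Hartree equations, with a number of exchanges that is fixed before $\eps$ is taken small. The work closest to ours is that of Baldi {\it et al.}~\cite{BGGH} on the Kirchhoff equation, which preserves finite Fourier supports. They reduce a higher order normal form to two coupled pendulums, and follow its horseshoe by a Gronwall estimate during $O(\ln\eps^{-1})$ oscillations.

Our main result, Theorem 1, establishes the scenario of Ref.~\cite{BCLV} (six modes, two mirror resonances, chaotic exchanges) for the untruncated water wave equations. Five-wave resonances take the place of the Benjamin-Feir ones. The number of freely prescribed exchanges is of order $\eps^{-1/2}$, so that they last for a time of the order of the lifespan of Ref.~\cite{BFP}. As in Ref.~\cite{BGGH}, we reduce the problem to two pendulums. To get past logarithmic times, we never compare a wave with one fixed orbit of the reduced system. We instead apply a shooting argument, in the spirit of Hastings and McLeod~\cite{HM}, to the exact solutions themselves. Theorem 2 proves chaos in the model of Ref.~\cite{BCLV}, with its published coefficients.

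In Sec.~\ref{s2} we derive the reduced system and bound the errors. Section~\ref{s3} describes one resonance. The two theorems are stated and proved in Sec.~\ref{s4}. The normal form is computed in the Appendix.

\section{The model}
\label{s2}

\subsection{Equations of motion}

We take the gravity equal to $1$ and the period equal to $2\pi$. The elevation $\eta$ has zero mean, and the surface potential $\psi$ is defined up to a constant. They satisfy
\begin{equation}\label{ww}
\eta_t=G(\eta)\psi,\qquad
\psi_t=-\eta-\frac{\psi_x^2}{2}+\frac{(G(\eta)\psi+\eta_x\psi_x)^2}{2(1+\eta_x^2)},
\end{equation}
where $G(\eta)$ is the Dirichlet-Neumann operator in infinite depth. We define complex amplitudes and norms by
$$
\frac{|D|^{-1/4}\eta+i|D|^{1/4}\psi}{\sqrt2}=\frac1{\sqrt{2\pi}}\sum_{k\ne0}a_ke^{ikx},
\qquad \|a\|_s^2=\sum_k|k|^{2s}|a_k|^2 .
$$
Then $\dot a_k=-i\,\partial H/\partial a_k^*$, and the quadratic part of the energy $H$ is $\sum\omega_k|a_k|^2$ with $\omega_k=\sqrt{|k|}$. We use three published results.

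\begin{itemize}
\item[(F1)] For large half-integers $s$, the map $\eta\mapsto G(\eta)$ is analytic from a neighborhood of $0$ in $H^s$ to the bounded operators $H^s\to H^{s-1}$~\cite{BMV}. Hence, for all large $s$, the vector field of $H$ is analytic near $0$ from $H^{s+3}$ to $H^s$.
\item[(F2)] For large $s$ and small $\eps$, data of size $\eps$ in $H^{s+2}\times H^{s+2}$ give a unique classical solution of (\ref{ww}) for $|t|\le c_0\eps^{-3}$, and it remains $O(\eps)$ in $H^s\times H^s$ (Theorem 1.2 of Ref.~\cite{BFP}).
\item[(F3)] The Birkhoff normal form has no cubic term. In the actions $N_k=|b_k|^2$ of the normal variables, its quartic term is~\cite{DZ,CW,BFP}
\begin{equation}\label{K4}
K_4=\tfrac12N\cdot BN,\qquad \pi B_{jk}=jk\min(|j|,|k|)-\tfrac12|k|^3\delta_{jk}.
\end{equation}
This is the formula of Theorem 1.1 of Ref.~\cite{BFP}, written as in Ref.~\cite{HXC}.
\end{itemize}

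\subsection{Two mirror resonances}

We consider the modes $\Lambda=(9,-9,16,-16,25,-25)$, always listed in this order. They satisfy
$$
9+9+(-9)=25+(-16),\qquad 2\omega_9+\omega_{-9}=\omega_{25}+\omega_{-16},
$$
and the same relations with all wave numbers reversed. We call the other modes {\it exterior}. The following lemma is proved in the Appendix.

\medskip\noindent{\bf Lemma 1.} {\it There are an integer $d$, a polynomial map $a\mapsto b$ and a real quintic Hamiltonian $K_5$, with coefficients $O(\max|k|^{d-1})$, which have the following properties.

(i) Along a solution with $\|a\|_{4d}=O(\eps)$, we have $\|b-a\|_{3d}=O(\eps^2)$ and
\begin{equation}\label{nf}
\dot b_k=-i\big(\omega_k+(BN)_k\big)b_k-i\frac{\partial K_5}{\partial b_k^*}+R_k,\qquad \|R\|_{3d}=O(\eps^5).
\end{equation}

(ii) The part of $K_5$ without exterior factors is
\begin{equation}\label{K5}
W\big(b_9^2b_{-9}b_{-16}^*b_{25}^*+b_{-9}^2b_9b_{16}^*b_{-25}^*+c.c.\big),\qquad W=-\frac{3645\sqrt{15}}{\pi^{3/2}}.
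\end{equation}

(iii) No monomial of $K_5$ has exactly one exterior factor, and only finitely many have exactly two.}
\medskip

The two resonance vectors are $\ell^+=(2,1,0,-1,-1,0)$ and $\ell^-=(1,2,-1,0,0,-1)$. From now on $B$ is restricted to $\Lambda$. Equation (\ref{K4}) gives
\begin{equation}\label{Bl}
2\pi B\ell^+=(-1458,\,-729,\,-2016,\,6112,\,1225,\,14400),
\end{equation}
and $B\ell^-$ follows by exchanging $k$ and $-k$. Therefore
$$
\ell^\pm\cdot B\ell^\pm=-A,\qquad \ell^+\cdot B\ell^-=-\kappa A,\qquad A=\frac{5491}{\pi},\qquad\kappa=\frac{450}{323}.
$$

The quartic frequency shifts would in general detune the resonances. To avoid this we choose, for a parameter $0<\mu<1$, the positive actions
$$
n_{\pm9}=\tfrac{3351200}{81}(1+\mu),\qquad
(n_{16},n_{-16},n_{25},n_{-25})=(13175\mu,\ 13175,\ 8128,\ 8128\mu).
$$
They satisfy $\ell^\pm\cdot Bn=0$. This follows from (\ref{Bl}) and from
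$$
6112\cdot13175+1225\cdot8128=14400\cdot8128-2016\cdot13175=2187\cdot\tfrac{3351200}{81}.
$$
The moduli of the two monomials in (\ref{K5}) are $\rho_\pm(N)=N_{\pm9}(N_{\mp9}N_{\mp16}N_{\pm25})^{1/2}$. Since $\rho_-(n)=\mu\rho_+(n)$, the parameter $\mu$ is the relative strength of the second resonance. We set
$$
\beta=\sqrt{\frac{2|W|\rho_+(n)}{A}},\qquad \lambda=A\beta,\qquad \nu_*=\frac1{20},\qquad
\ell'=\frac{\ell^--\kappa\ell^+}{1-\kappa^2},
$$
and $\bar N=\eps^2n-\beta\eps^{5/2}\nu_*\ell'$.

Our initial conditions depend on a phase $\phi_0\in[-\pi/2,\pi/2]$:
\begin{equation}\label{data}
a(0)=a^0+\eps^2f,\qquad a^0_k=e^{i\alpha_k}\big(\bar N_k-2\beta\eps^{5/2}\ell_k^+\big)^{1/2}\quad (k\in\Lambda).
\end{equation}
Here $\alpha_{25}=\pi$, $\alpha_{-25}=\phi_0$, the other $\alpha_k$ vanish, and $a^0$ has no exterior modes. The perturbation $f$ is arbitrary but independent of $\phi_0$, with $\|f\|_s\le1$. We fix $s$ so large that (F2) gives $\|a(t)\|_{4d+1}=O(\eps)$ for $0\le t\le c_0\eps^{-3}$. In the rest of this section, constants may depend on $\mu$ but not on $\eps$, $t$, $\phi_0$ or $f$.

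By this bound and the equation, the family of solutions is relatively compact in $C([0,c_0\eps^{-3}];H^{4d})$, and its limits are solutions. Uniqueness then shows that $a(t)$ and $b(t)$ are jointly continuous in $(t,\phi_0)$.

\subsection{The exterior modes}

Let $b^\perp$ be the exterior part of $b$. The first term on the right of (\ref{nf}) does not change $|b_k|$. Lemma 1(iii) therefore gives
$$
\frac{d}{dt}\|b^\perp\|_0^2\le C\eps^3\|b^\perp\|_0^2+C\eps^2\|b^\perp\|_d^3+C\eps^5\|b^\perp\|_0 .
$$
The first term comes from the finitely many monomials with two exterior factors, and the second from those with at least three. Interpolation removes the loss of derivatives:
$$
\|b^\perp\|_d^3\le\|b^\perp\|_0^2\,\|b^\perp\|_{3d}\le C\eps\|b^\perp\|_0^2 .
$$
Since $\|b^\perp(0)\|_0=O(\eps^2)$, Gronwall's inequality gives, for all $0\le t\le c_0\eps^{-3}$,
\begin{equation}\label{ext}
\|b^\perp\|_0=O(\eps^2),\qquad \|b^\perp\|_d^2\le\|b^\perp\|_0\|b^\perp\|_{2d}=O(\eps^3).
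\end{equation}
Thus the exterior modes shift the frequencies of $\Lambda$ by $O(\eps^3)$. Through $K_5$, they contribute $O(\eps^2\|b^\perp\|_d^2)=O(\eps^5)$ to $\dot b_k$ for $k\in\Lambda$.

\subsection{Reduction to two degrees of freedom}

Since $\dot N_k=O(\eps^5)$, we may decrease $c_0$ so that $N_k\ge\eps^2n_k/2$ on $\Lambda$ during the whole time interval. We write $b_k=\sqrt{N_k}e^{-i\Phi_k}$ with continuous real angles, and put $\theta=\ell^+\cdot\Phi$ and $\phi=\ell^-\cdot\Phi$. The six modes obey
\begin{align*}
\dot N&=2W\big(\rho_+(N)\sin\theta\;\ell^++\rho_-(N)\sin\phi\;\ell^-\big)+O(\eps^6),\\
\dot\Phi&=\omega+BN+O(\eps^3).
\end{align*}
As $\kappa^2\ne1$, there is a unique decomposition
\begin{equation}\label{dec}
N=\eps^2n-\beta\eps^{5/2}(P\ell^++\nu\ell')+Z,\qquad \ell^\pm\cdot BZ=0 .
\end{equation}
The vector $Z$ collects four approximate Manley-Rowe invariants. We have $Z(0)=O(\eps^3)$ and $\dot Z=O(\eps^6)$, so $Z=O(\eps^3)$ throughout.

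Let $X=(\theta,P,\phi,\nu)$ and $\mathcal D=\{|P|\le3,\ |\nu-\nu_*|\le\nu_*/2\}$. In $\mathcal D$ we have $\rho_\pm(N)=\eps^5\rho_\pm(n)(1+O(\eps^{1/2}))$. We introduce the slow time $\tau=\lambda\eps^{5/2}t$, and use $\ell^-=\kappa\ell^++(1-\kappa^2)\ell'$ and $\beta\lambda=-2W\rho_+(n)$. We find that, while it is in $\mathcal D$, the curve $X(\tau)$ satisfies
\begin{equation}\label{red}
\theta'=P,\qquad P'=\sin\theta+\mu\kappa\sin\phi,\qquad
\phi'=\kappa P+\nu,\qquad \nu'=\mu(1-\kappa^2)\sin\phi,
\end{equation}
up to an error $O(\eps^{1/2})$ in each equation. Moreover $X(0)=(\pi,2,\phi_0,\nu_*)+O(\eps^{1/2})$.

System (\ref{red}) conserves
$$
h=E+\frac{\nu^2}{2(1-\kappa^2)}+\mu\cos\phi,\qquad\text{where}\quad E=\frac{P^2}2+\cos\theta-1 .
$$
Along the water wave we therefore have $h'=O(\eps^{1/2})$. Hence there is $c_1\in(0,\lambda c_0]$, depending only on $\mu$, such that
\begin{equation}\label{drift}
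|h(X(\tau))-h(X(0))|\le\mu\qquad\text{for }0\le\tau\le c_1\eps^{-1/2},
\end{equation}
as long as $X$ has remained in $\mathcal D$.

\section{Dynamics with one resonance}
\label{s3}

For $\mu=0$, system (\ref{red}) is a pendulum of energy $E$, and $\nu$ is constant. The hyperbolic points are at $\theta\in2\pi\mathbb Z$. We use the section $\Sigma=\{\theta\in\pi+2\pi\mathbb Z\}$. For $\nu=\nu_*$, the separatrix which crosses $\Sigma$ at $\tau=0$ in the direction $\sigma=\pm1$ is
\begin{equation}\label{sep}
\theta=\theta(0)+\sigma S(\tau),\qquad P=2\sigma\sech\tau,\qquad
\phi=\phi(0)+\nu_*\tau+\sigma\kappa S(\tau),
\end{equation}
with $S(\tau)=2\arctan\sinh\tau$. By (\ref{dec}), it describes a burst. If $\sigma=1$, the modes $\pm9$ give energy to the modes $-16$ and $25$ and then recover it. If $\sigma=-1$, the exchange goes the other way.

For $\mu>0$ we have $E'=\mu\kappa P\sin\phi$. The variations of $E/\mu$ along the two halves of a burst are thus approximated by the Melnikov integrals
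$$
J^\pm_\sigma(\phi)=2\sigma\kappa\int_{\pm\tau>0}\sech\tau\,\sin\big(\phi+\nu_*\tau+\sigma\kappa S(\tau)\big)\,d\tau,
\qquad |J_\sigma^\pm|\le\pi\kappa<4.4 .
$$
Since $S$ is odd,
\begin{equation}\label{mel}
J_\sigma^+(\phi)+J_\sigma^-(\phi)=m_\sigma\sin\phi,\qquad J_\sigma^+(\pm\pi/2)=\pm m_\sigma/2,
\end{equation}
where $m_\sigma=2\sigma\kappa\int_{\mathbb R}\sech\tau\cos(\nu_*\tau+\sigma\kappa S)\,d\tau$. If $\nu_*$ is replaced by $0$, the substitution $dS=2\sech\tau\,d\tau$ gives the value $2\sigma\sin\pi\kappa$. Its modulus exceeds $\sqrt3$, because $4/3<\kappa<3/2$. Restoring $\nu_*$ changes it by at most $2\kappa\nu_*\int|\tau|\sech\tau\,d\tau\le8\kappa\nu_*<0.6$. We conclude that
\begin{equation}\label{m}
|m_\sigma|>1\qquad\text{for }\sigma=\pm1 .
\end{equation}

\section{Dynamics with two resonances}
\label{s4}

\subsection{From one burst to the next}

The return to $\Sigma$ is described by the separatrix map of Chirikov~\cite{Ch}. We prove the version that we need.

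\medskip\noindent{\bf Lemma 2.} {\it Fix $w_*\in(0,1)$. Consider a solution of (\ref{red}) starting on $\Sigma$ with $\sgn P=\sigma$, $|E|\le5\mu$ and $|\nu-\nu_*|\le\sqrt\mu$. Assume that
\begin{equation}\label{w}
w=E(0)/\mu+J^+_\sigma(\phi(0))
\end{equation}
satisfies $w_*\le|w|\le1$. For small $\mu$, the solution stays in the interior of $\mathcal D$ until its first return to $\Sigma$, at a time $T$, and $\sgn P(T)=\hat\sigma:=\sigma\sgn w$. Uniformly as $\mu\to0$,
\begin{align}
T&=\ln\frac{32}{\mu|w|}+o(1),\label{T}\\
\phi(T)&=\phi(0)+\nu_*T+\pi\kappa(\sigma+\hat\sigma)+o(1),\label{ph}\\
E(T)/\mu&=w+J^-_{\hat\sigma}(\phi(T))+o(1),\label{ET}\\
P(\tau)&=2\sigma\sech\tau+2\hat\sigma\sech(\tau-T)+o(1),\quad \nu(\tau)=\nu_*+o(1)\quad\text{on }[0,T].\label{prof}
\end{align}}

\noindent{\it Proof.} Let $u=\theta-\theta(0)-\sigma\pi$, so that $E=P^2/2-2\sin^2(u/2)$. Fix $r>0$ small compared with $w_*$. The constants below depend only on $w_*$.

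Until $|u|=r$, the solution converges to (\ref{sep}) as $\mu\to0$. This first stage lasts $\ln(4/r)+O(r)+o(1)$, and it ends with $E/\mu=w+O(r)+o(1)$.

Next, suppose that $|u|\le r$ and $\frac12\le E/(\mu w)\le2$. If $w>0$, then $P$ does not vanish and $u$ is monotone. If $w<0$, then $|u|\ge\sqrt{\mu w_*}$. In that case $P'=(1+O(\sqrt\mu))\sin u$ has a constant sign, and $u$ turns at most once. In both cases the total variation of $u$ is at most $2r$. Since $|E'|\le\mu\kappa|u'|$, we still have $E/\mu=w+O(r)+o(1)$. The assumption on $E$ therefore persists until the solution leaves $|u|\le r$. It leaves by the opposite side if $w>0$, and by the same side if $w<0$.

For $w>0$, this second stage lasts $\int_{-r}^r(2E+4\sin^2(u/2))^{-1/2}du$. For $w<0$, it lasts $\int dP/|P'|$, taken over $|P|\le r+O(r^3)+o(1)$, where
$$
|P'|=(P^2+2|E|)^{1/2}\big(1+O(P^2+\sqrt\mu)\big).
$$
Inserting the upper and lower bounds for $|E|$, we obtain in both cases
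$$
\int_{-r}^r\frac{dv}{\sqrt{v^2+2\mu|w|}}+O(r)+o(1)=\ln\frac{2r^2}{\mu|w|}+O(r)+o(1).
$$
During this stage $|P|\le r+o(1)$. Since $\nu'=O(\mu)$, we also have $\nu-\nu_*=O(\sqrt\mu)$ on these time scales.

In the third stage, the solution converges to the incoming half of a separatrix of direction $\hat\sigma$. It reaches $\Sigma$ after a time $\ln(4/r)+O(r)+o(1)$, while $E/\mu$ changes by $J^-_{\hat\sigma}(\phi(T))+O(r)+o(1)$.

We add the three stages, and let $\mu\to0$ and then $r\to0$. This gives (\ref{T}), (\ref{ET}) and (\ref{prof}). Integrating $\phi'=\kappa\theta'+\nu$ gives (\ref{ph}). \hfill$\square$

\subsection{Chaotic exchanges of energy in the exact equations}

\noindent{\bf Theorem 1.} {\it Let $0<\gamma\le1/4$. For every sufficiently small $\mu>0$ there are $c,C,\eps_0>0$ with the following property. Let $0<\eps<\eps_0$, $\|f\|_s\le1$ and $M=\lfloor c\,\eps^{-1/2}\rfloor$. Let $\sigma_0=1$, and let $\sigma_1,\dots,\sigma_M\in\{-1,1\}$ be arbitrary. Then there are a phase $\phi_0\in[-\pi/2,\pi/2]$ and numbers $0=\tau_0<\dots<\tau_M$, with
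$$
\ln(1/\mu)\le\tau_{j+1}-\tau_j\le2\ln(1/\mu),
$$
such that the solution of (\ref{ww}) with initial condition (\ref{data}) exists for $0\le\lambda\eps^{5/2}t\le\tau_M$ and satisfies there
\begin{gather}
\Big|\,|a_k(t)|^2-\bar N_k+2\beta\eps^{5/2}\ell_k^+\sum_{j=0}^M\sigma_j\sech(\lambda\eps^{5/2}t-\tau_j)\Big|\le\gamma\beta\eps^{5/2}\qquad(k\in\Lambda),\label{main}\\
\sum_{k\notin\Lambda}|a_k(t)|^2\le C\eps^4.\label{main2}
\end{gather}}

\noindent{\it Proof.} We take $w_*=\frac14e^{-4\pi/\nu_*}$ and fix $\mu$ small. We then choose $c$ such that $2M\ln(1/\mu)+1\le c_1\eps^{-1/2}$ for small $\eps$. All times below thus lie in the range of (\ref{drift}).

{\it One burst.} Suppose that at some time the curve $X$ of the water wave is within $O(\eps^{1/2})$ of a point satisfying the hypotheses of Lemma 2. We compare it with the solution of (\ref{red}) issued from that point, during the time $T+1\le2\ln(1/\mu)$. This time does not depend on $\eps$. The two curves therefore stay within $C(\mu)\eps^{1/2}$ of each other in $C^1$ norm. The crossing at time $T$ is transverse, since $|P|$ is close to $2$. Hence $X$ has a unique crossing of $\Sigma$ near that time, and it depends continuously on the curve. For $\eps<\eps_0(\mu)$, the curve $X$ thus stays in $\mathcal D$ and obeys (\ref{T})--(\ref{prof}) as well. We can make all the errors $o(1)$ as small as we wish by the choice of $\mu$.

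{\it Induction.} We construct nested compact intervals $I_0\supset\dots\supset I_M$ of phases $\phi_0$. On $I_j$, the curve $X$ stays in $\mathcal D$ until a time $\tau_j$, continuous in $\phi_0$, and it has made $j$ passages as above with the directions $\sigma_0,\dots,\sigma_j$. Let $X_j=X(\tau_j)$ for $j\ge1$, and $X_0=(\pi,2,\phi_0,\nu_*)$. Let $\phi_j$ and $w_j$ be the values of $\phi$ and of (\ref{w}) at $X_j$. We require the following on $I_j$:
\begin{itemize}
\item[(a)] $X_j\in\Sigma$, with $\sgn P=\sigma_j$, $|E|\le5\mu$ and $|\nu-\nu_*|\le\sqrt\mu$;
\item[(b)] the range of $\phi_j$ is an interval of length $\pi$;
\item[(c)] the range of $w_j$ contains $[-1/2,1/2]$.
\end{itemize}
These properties hold on $I_0=[-\pi/2,\pi/2]$ by (\ref{mel}) and (\ref{m}).

Assume that they hold on $I_j$. By (c), there is a compact subinterval $I'$ on which the range of $\sigma_j\sigma_{j+1}w_j$ is exactly $[w_*,1/4]$. On $I'$ the next crossing time $\tau_{j+1}$ is defined and continuous, and the direction of the crossing is $\sigma_{j+1}$. The bounds on $\tau_{j+1}-\tau_j$ follow from (\ref{T}).

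By (\ref{ET}), at $X_{j+1}$ we have $|E|/\mu\le1/4+4.4+o(1)<5$. By (\ref{drift}) and the definition of $h$, we then have $|\nu^2-\nu_*^2|\le18(\kappa^2-1)\mu$. Since $\nu>0$ in $\mathcal D$, this proves (a).

By (\ref{T}) and (\ref{ph}),
$$
\phi_{j+1}=\phi_j-\nu_*\ln|w_j|+\text{const}+o(1)\qquad\text{on }I'.
$$
The second term varies by $4\pi$, and the first by at most $\pi$. The range of $\phi_{j+1}$ thus has length greater than $2\pi$, and it contains $[l\pi-\pi/2,l\pi+\pi/2]$ for some integer $l$. We choose $I_{j+1}\subset I'$ on which the range is exactly this interval. This proves (b).

Finally, (\ref{ET}) and (\ref{mel}) give
$$
w_{j+1}=w_j+m_{\sigma_{j+1}}\sin\phi_{j+1}+o(1).
$$
On $I_{j+1}$ the sine takes the values $1$ and $-1$, while $|w_j|\le1/4$. Property (c) follows from (\ref{m}).

Each step starts from the actual position of the wave and restores (a)--(c) with the same constants. The smallness required of $\mu$ and $\eps$ therefore does not depend on $j$.

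{\it Conclusion.} We take $\phi_0\in I_M$. On $[\tau_j,\tau_{j+1}]$, the terms $\sech(\tau-\tau_i)$ with $i\ne j,j+1$ add up to $O(\mu)$. By (\ref{prof}), we get $P=2\sum\sigma_j\sech(\tau-\tau_j)+o(1)$ and $\nu=\nu_*+o(1)$, uniformly on $[0,\tau_M]$. We insert this in (\ref{dec}) and use $Z=O(\eps^3)$ and $|a_k|^2=N_k+O(\eps^3)$. This gives (\ref{main}). Inequality (\ref{main2}) follows from (\ref{ext}) and Lemma 1(i). \hfill$\square$

\subsection{Sensitivity to the initial conditions}

\noindent{\bf Corollary.} {\it There are two initial conditions of the form (\ref{data}), with $\|a(0)-\tilde a(0)\|_s\le C\eps\,2^{-M}$, whose solutions satisfy $\big||a_{25}(t)|-|\tilde a_{25}(t)|\big|\ge\eps^{3/2}/C$ at some time $t\le c_0\eps^{-3}$.}
\medskip

\noindent{\it Proof.} Among the $2^M$ sequences of signs, two distinct ones, $\sigma$ and $\tilde\sigma$, have phases within $\pi/(2^M-1)$ of each other. Suppose that the corresponding sums in (\ref{main}) differ by at most $1/2$ on their common interval. Assume that $|\tau_j-\tilde\tau_j|\le2$, which is true for $j=0$, and say that $\tau_{j+1}\le\tilde\tau_{j+1}$. At the slow time $\tau_{j+1}$, the two sums are $\sigma_{j+1}+O(\mu)$ and $\tilde\sigma_{j+1}\sech(\tau_{j+1}-\tilde\tau_{j+1})+O(\mu)$. This forces $\sigma_{j+1}=\tilde\sigma_{j+1}$ and $|\tau_{j+1}-\tilde\tau_{j+1}|\le2$. By induction $\sigma=\tilde\sigma$, which is a contradiction. Hence $|a_{25}|^2$ and $|\tilde a_{25}|^2$ differ at some time by at least $(1-2\gamma)\beta\eps^{5/2}$. Both moduli are $O(\eps)$, and the claim follows. \hfill$\square$

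\subsection{Two Benjamin-Feir resonances}

We now turn to the truncated Hamiltonian of Ref.~\cite{BCLV}, and in this subsection we label the modes as is done there. It reads
$$
H_{BF}=\sum_\pm\Big[N_{\pm1}+3N_{\pm2}+2N_{\pm3}+W_0\,{\rm Re}\big(b_{\pm1}b_{\pm2}b_{\pm3}^{*2}\big)\Big]+Q(N),
$$
where $W_0=0.52648$ and $Q$ is the quadratic form tabulated in the Appendix of that paper. The four quantities $n_{\pm j}=N_{\pm j}+N_{\pm3}/2$, $j=1,2$, are conserved. Where the side bands do not vanish, we use the reduced variables $\zeta_\pm=b_{\pm3}e^{i(\Phi_{\pm1}+\Phi_{\pm2})/2}$, which are defined up to sign, and $x_\pm=|\zeta_\pm|^2$. Up to a constant, the reduced Hamiltonian is
\begin{equation}\label{BF}
\sum_\pm\Big[-\frac{d_\pm}2x_\pm+\frac{\Omega_2}4x_\pm^2
+\frac{W_0}2\sqrt{(2n_{\pm1}-x_\pm)(2n_{\pm2}-x_\pm)}\;{\rm Re}\,\zeta_\pm^2\Big]+\frac{\Omega_3}4x_+x_- .
\end{equation}
The tabulated values give, after rounding, $\Omega_2=-3.964$, $\Omega_3=-16.093$ and
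$$
d_\pm=0.13925\,n_{\pm1}-1.02587\,n_{\pm2}+0.16049\,n_{\mp1}-13.67839\,n_{\mp2}.
$$

\noindent{\bf Theorem 2.} {\it For a nonempty open set of values of the energy and of the four invariants, Hamiltonian (\ref{BF}) has a hyperbolic periodic orbit with a transverse homoclinic orbit. It therefore has a Smale horseshoe and positive topological entropy.}
\medskip

\noindent{\it Proof.} We use Lerman's theorem~\cite{Le} (see also Ref.~\cite{GR}). It concerns an analytic Hamiltonian with two degrees of freedom and an orbit homoclinic to a saddle-center. Take coordinates on the center plane in which the linear flow is a rotation. If the scattering map of the normal variational equation is not a rotation, then every sufficiently small Lyapunov periodic orbit has homoclinic orbits which are transverse in its energy level.

For $n_1=1$ and $n_{-1}=0$, the equations $d_+=d_-=0$ have the positive solution $n_2\approx0.01103$, $n_{-2}\approx0.00935$. For small $\delta>0$ and $0<n_{-1}\ll\delta^2$, we can thus choose nearby values of $n_{\pm2}$ with $d_+=0$ and $d_-=-2\delta$.

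The plane $\zeta_-=0$ is invariant, and its origin is a saddle. On the zero level of (\ref{BF}) in this plane, $x=x_+$ obeys
$$
\dot x^2=x^2q(x),\qquad q(x)=W_0^2(2-x)(2n_2-x)-\Omega_2^2x^2/4 .
$$
The polynomial $q$ is concave, with $q(0)>0>q(2n_2)$. It has a simple root $x_*\in(0,2n_2)$, which gives a homoclinic orbit. With $D=(\Omega_2^2/4-W_0^2)^{1/2}\approx1.911$, we have
$$
\int_{\mathbb R}x\,dt=2\int_0^{x_*}\frac{dx}{\sqrt{q(x)}}=\frac2D\arctan\frac{2D\sqrt{n_2}}{W_0(1+n_2)}.
$$
The argument of the arctangent lies in $(0.74,0.77)$, so the integral lies in $(0.66,0.69)$. Hence $V(t)=\Omega_3x(t)/4$ satisfies $2.6<|\int V\,dt|<2.8$.

The normal variational equation is $i\dot\zeta=(\delta+V)\zeta+W_0\sqrt{n_{-1}n_{-2}}\,\zeta^*$. We define a small $r>0$ by $\delta\tanh2r=W_0\sqrt{n_{-1}n_{-2}}$. The canonical substitution $\zeta=y\cosh r-y^*\sinh r$ gives
$$
i\dot y=\dot\chi\,y-V\sinh2r\;y^*,\qquad \chi(t)=\int_0^t\Big(\frac{\delta}{\cosh2r}+V\cosh2r\Big)dt' .
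$$
At the equilibrium, where $V=0$, this flow is a rotation, so the origin is a saddle-center. The function $v=e^{i\chi}y$ solves $\dot v=i\sinh2r\,Ve^{2i\chi}v^*$. In $v(+\infty)$, the coefficient of $v^*(-\infty)$ is therefore
$$
i\sinh2r\int_{\mathbb R} Ve^{2i\chi}dt+O(r^2),
$$
uniformly in $\delta$. As $(\delta,r)\to0$, the integrand tends to an exact derivative. By dominated convergence, the modulus of the integral tends to $|\sin\int V\,dt|\ne0$. The scattering map is thus not a rotation, and Lerman's theorem applies. Transversality persists under small changes of the energy and of the invariants. The horseshoe follows from the Smale-Birkhoff theorem. \hfill$\square$

\section{Conclusion}

We have shown that two mirror resonances on six modes produce chaotic exchanges of energy in the exact equations of deep water waves. One segment of initial conditions, along which a single phase varies, realizes all $2^M$ sequences of $M$ bursts, with $M$ of order $\eps^{-1/2}$. This remains true under any smooth perturbation of size $\eps^2$ of the data. We have also proved that the Benjamin-Feir model of Ref.~\cite{BCLV} is chaotic.

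Theorem 1 concerns a finite time and an exchanged fraction of the energy of order $\eps^{1/2}$. Its thresholds on $\mu$ and $\eps$ are very small and have not been optimized. The open set of Theorem 2 is not claimed to contain the parameter values plotted in Ref.~\cite{BCLV}. Whether chaotic water waves persist for all time remains open.

\appendix
\section*{Derivation of the Hamiltonian given by Eq.~(\ref{K5})}

\subsection*{The transformation}

We call a homogeneous polynomial {\it tempered} if it conserves momentum and its coefficients are bounded by a power of the largest wave number. The Taylor terms of $H$ are tempered, as one sees by testing (F1) on exponentials. A Poisson bracket of tempered polynomials is tempered, because momentum conservation determines the contracted index. A tempered vector field loses a fixed number of derivatives in all Sobolev norms of index at least $1$.

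A nonzero sum of at most five terms $\pm\sqrt{|k_i|}$, with $|k_i|\le L$, is an algebraic integer of degree at most $32$. Its conjugates are bounded by $5\sqrt L$, and their product is a nonzero integer. Its modulus is therefore at least $(5\sqrt L)^{-31}$. Consequently the generators of degrees $3$, $4$ and $5$ of the Birkhoff normalization, chosen without resonant terms, are tempered. So are $K_5$ and the Taylor terms of the formal normalizing map.

We define $b(a)$ as the Taylor polynomial of degree four of this map. We do not need it to be invertible. By (F1), $R$ is an analytic function of $a$ with a fixed loss of derivatives. By construction and (F3), its terms of degree at most four vanish. Taking $d$ large proves Lemma 1(i). The construction commutes with the reflection $k\mapsto-k$.

\subsection*{The resonant monomials}

Consider a resonant quintic monomial with three given factors in $\Lambda$. The other two have signed frequencies $u,v$ and signed wave numbers $\pm u^2,\pm v^2$. The three given factors fix $u+v$ and $\pm u^2\pm v^2$. These numbers are not both zero, since there is no three-wave resonance. If the two signs agree, $u$ and $v$ are bounded. If they differ, then $u+v\ne0$, and $u-v$ is determined. So there are only finitely many such monomials.

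Suppose now that four factors are in $\Lambda$, with frequencies $m_i\in\{3,4,5\}$. The fifth frequency is a positive integer $m$, and momentum conservation requires $m^2=|\sum\pm m_i^2|$. The nonzero values of this sum are listed below, with the squares in bold.
\begin{center}
\begin{tabular}{|c|l||c|l||c|l|}
\hline
3333&18, {\bf36}&3334&7, 11, {\bf25}, 43&3344&14, 18, 32, 50\\
4444&32, {\bf64}&3335&2, {\bf16}, 34, 52&3355&18, 32, 50, 68\\
5555&50, {\bf100}&3345&{\bf9}, 23, 27, 41, 59&4455&18, 32, 50, 82\\
3444&7, {\bf25}, 39, 57&3445&2, {\bf16}, 34, 48, 66&4445&{\bf9}, 23, 41, 73\\
3555&{\bf16}, 34, 66, 84&3455&7, {\bf25}, 43, 57, 75&4555&{\bf9}, 41, 59, 91\\
\hline
\end{tabular}
\end{center}
The five frequencies are thus $(m_1,m_1,m_1,m_1,2m_1)$, $(3,3,3,4,5)$, $(3,4,4,4,5)$ or $(3,4,5,5,5)$. The last two lists cannot be split into two parts of equal sum. The second gives exactly the monomials of (\ref{K5}). The first gives $b_k^3b_{-k}^*b_{4k}^*$ and its conjugate. It remains to compute $W$ and to show that this last monomial is absent.

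\subsection*{The coefficients}

Five-wave coefficients were computed in Refs.~\cite{DLZ,Lv,ACUZZ}, and the vanishing below is a case of the known vanishing in the ``one-minus'' sector~\cite{Us,ACUZZ}. We give a short direct derivation of the two values that we need.

Up to a function of time, write the velocity potential as $\frac12F_+(x-iy,t)+\frac12F_-(x+iy,t)$. Here $F_+$ contains only positive wave numbers and $F_-$ only negative ones. On the surface we use the coordinate $\alpha=x-i\eta$, and we set
$$
\xi(\alpha,t)=2i\eta,\qquad F=F_+(\alpha,t),\qquad \Gamma=F_-(\alpha+\xi,t).
$$
A fluid particle satisfies $d(x\pm iy)/dt=F_\pm'$. The kinematic and Bernoulli conditions therefore become
\begin{equation}\label{hol}
\xi_t=F_\alpha-\Gamma_\alpha,\qquad F_t+\Gamma_t-i\xi+\frac{\Gamma_\alpha^2}{1+\xi_\alpha}=C(t).
\end{equation}
Whenever $\Gamma_\alpha^2=0$, they imply
\begin{equation}\label{lin}
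(\partial_t^2-i\partial_\alpha)F+(\partial_t^2+i\partial_\alpha)\Gamma=C'(t).
\end{equation}

As identities between Taylor coefficients, all these relations remain valid when $b_k$ and $b_k^*$ are treated as independent. We take them to be polynomials in parameters $p,q,r$ with $p^3=q^2=r^2=0$, so that all series terminate. We attach to $p,q,r$ the pairs $(k,\Omega)=(9,3),(16,-4),(-9,3)$, and add pairs under multiplication. The products $p^2$, $pq$, $pr$, $qr$, $p^2q$, $p^2r$, $pqr$, $p^2qr$ then carry
$$
(18,6),\ (25,-1),\ (0,6),\ (7,-1),\ (34,2),\ (9,9),\ (16,2),\ (25,5).
$$
Only the last satisfies $\Omega^2=|k|$. Hence the normal form has the exact solution
$$
b_9=pe^{-3it},\qquad b_{-16}^*=qe^{4it},\qquad b_{-9}=re^{-3it},\qquad b_{25}=-iWt\,p^2qr\,e^{-5it},
$$
with all other variables equal to zero.

The formal inverse transformation turns it into a solution of (\ref{hol}). In this solution, each monomial in $p,q,r$ multiplies a constant times its exponential $e^{i(k\alpha-\Omega t)}$. The only exception is a secular term proportional to $t\mathcal E$, where $\mathcal E=p^2qr\,e^{i(25\alpha-5t)}$. Since $\eta=(4\pi)^{-1/2}\sum|k|^{1/4}(a_ke^{ikx}+a_k^*e^{-ikx})$, the secular term of $\xi$ is $\sqrt{5/\pi}\,Wt\mathcal E$.

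We now compute this term from (\ref{hol}). The only monomial with a negative wave number is $r$. Therefore $F_-$ is given by the linear theory,
$$
F_-(z,t)=-\frac{ir}{\sqrt{3\pi}}\,e^{-i(9z+3t)},
$$
and $\Gamma_\alpha^2=0$. Modulo $r$ we have $\Gamma=0$, and (\ref{lin}) forces the coefficients of $p^2$, $pq$ and $p^2q$ in $F$ to vanish. By (\ref{hol}) they also vanish in $\xi$, so that
$$
\xi=\frac{i}{\sqrt\pi}\Big(\sqrt3\,p\,e^{i(9\alpha-3t)}+2q\,e^{i(16\alpha+4t)}\Big)\pmod r .
$$
The coefficient of $\mathcal E$ in $\Gamma=F_-(\alpha,t)e^{-9i\xi}$ is then
$$
\Gamma_0=-\frac{i}{\sqrt{3\pi}}\cdot\frac{3\cdot9^3}{\pi^{3/2}}=-\frac{729\sqrt3\,i}{\pi^2}.
$$
If $F_0t\mathcal E$ is the secular term of $F$, Eq.~(\ref{lin}) gives $-10iF_0-50\Gamma_0=0$. By the second equation of (\ref{hol}), the secular term of $\xi$ is $-5F_0t\mathcal E=-25i\Gamma_0t\mathcal E$. Comparing the two expressions yields $W=-3645\sqrt{15}\,\pi^{-3/2}$. The mirror monomial has the same coefficient by reflection.

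For $b_k^3b_{-k}^*b_{4k}^*$ we may assume $k>0$. We repeat the argument with $b_k=pe^{-i\omega_kt}$, $b_{-k}^*=qe^{i\omega_kt}$ and $p^4=q^2=0$. The only resonant product is $p^3q$. All wave numbers are now positive, so $\Gamma=0$, and (\ref{lin}) allows no secular term. This coefficient therefore vanishes, which completes the proof of Lemma 1.

\begin{thebibliography}{99}
\bibitem{Za} V. E. Zakharov, J. Appl. Mech. Tech. Phys. {\bf 9}, 190 (1968).
\bibitem{CSY} E. A. Caponi, P. G. Saffman and H. C. Yuen, Phys. Fluids {\bf 25}, 2159 (1982).
\bibitem{Zu} J. A. Zufiria, J. Fluid Mech. {\bf 191}, 341 (1988).
\bibitem{BCLV} T. Benzekri, C. Chandre, R. Lima and M. Vittot, {\it A Hamiltonian system for interacting Benjamin-Feir resonances}, arXiv:nlin/0407060.
\bibitem{DZ} A. I. Dyachenko and V. E. Zakharov, Phys. Lett. A {\bf 190}, 144 (1994).
\bibitem{CW} W. Craig and P. A. Worfolk, Physica D {\bf 84}, 513 (1995).
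\bibitem{BFP} M. Berti, R. Feola and F. Pusateri, Commun. Pure Appl. Math. {\bf 76}, 1416 (2023); arXiv:1810.11549.
\bibitem{HXC} B. He, H. Xiao and J. Cao, {\it Quartic frequency shifts and polynomial lifespans for periodic deep-water gravity waves}, arXiv:2612.43530.
\bibitem{DLZ} A. I. Dyachenko, Y. V. Lvov and V. E. Zakharov, Physica D {\bf 87}, 233 (1995).
\bibitem{Lv} Y. V. Lvov, Phys. Lett. A {\bf 230}, 38 (1997).
\bibitem{ACUZZ} N. Arkani-Hamed, F. Calisto, N. Ussembayev, W. W. Zhao and Z. Zhou, {\it Surface water wave scattering and the hydrotope}, arXiv:2606.28280.
\bibitem{Lu} D. Lucas, M. Perlin, D.-Y. Liu, S. Walsh, R. Ivanov and M. D. Bustamante, Fluids {\bf 6}, 205 (2021).
\bibitem{LMMT} B. Langella, A. Maspero, F. Murgante and S. Terracina, {\it Transfer of energy for pure-gravity water waves with constant vorticity}, arXiv:2604.08343.
\bibitem{GGMP} F. Giuliani, M. Guardia, P. Martin and S. Pasquali, {\it Chaotic-like transfers of energy in Hamiltonian PDEs}, arXiv:2006.09309.
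\bibitem{BGGH} P. Baldi, F. Giuliani, M. Guardia and E. Haus, {\it Effective chaos for the Kirchhoff equation on tori}, arXiv:2303.00688.
\bibitem{HM} S. P. Hastings and J. B. McLeod, Amer. Math. Monthly {\bf 100}, 563 (1993).
\bibitem{BMV} M. Berti, A. Maspero and P. Ventura, {\it On the analyticity of the Dirichlet-Neumann operator and Stokes waves}, Rend. Lincei Mat. Appl. {\bf 33}, 611 (2022).
\bibitem{Ch} B. V. Chirikov, Phys. Rep. {\bf 52}, 263 (1979).
\bibitem{Le} L. M. Lerman, {\it Hamiltonian systems with loops of a separatrix of a saddle-center}, Selecta Math. Soviet. {\bf 10}, 297 (1991).
\bibitem{GR} C. Grotta Ragazzo, Commun. Math. Phys. {\bf 166}, 255 (1994).
\bibitem{Us} N. Ussembayev, {\it Non-interacting gravity waves on the surface of a deep fluid}, arXiv:1903.10854.
\end{thebibliography}

\end{document}
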